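# Zero-freeness of the antiferromagnetic Potts model with 3Δ/2 colours

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all sufficiently large $\Delta$ and all $q\ge 3\Delta/2$, we prove that the $q$-state Potts partition functions of graphs of maximum degree at most $\Delta$ have a common zero-free complex neighbourhood of $[0,1]$. The best previous threshold was $1.809\Delta$. For triangle-free graphs we lower the threshold from about $1.763\Delta$ to $1.31\Delta$. Both results give deterministic approximate counting of colourings in the same ranges. The proof establishes coupling independence through a maximum principle for the Glauber generator.

## 1. Introduction

Let $G=(V,E)$ be a finite simple graph. A *pinning* is any map $\tau:\Lambda\to[q]$ with $\Lambda\subseteq V$. Let $m_G(\sigma)$ be the number of monochromatic edges of a full or partial colouring $\sigma$, and put
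$$\widehat Z_G^\tau(z)=\sum_{\sigma\in[q]^V,\ \sigma|_\Lambda=\tau}z^{m_G(\sigma)-m_G(\tau)}.$$
For the empty pinning this is the Potts partition function $Z_G(z)$, and $Z_G(0)$ counts proper $q$-colourings. We ask when these polynomials have a zero-free neighbourhood of $[0,1]$ that is uniform over graphs of maximum degree at most $\Delta$.

### Previous results

Liu, Sinclair and Srivastava [LSS] proved zero-freeness for $q\ge2\Delta$, and Bencs, Berrekkal and Regts [BBR] for $q\ge1.998\Delta$. Shao and Shi [SS] showed that coupling independence implies zero-freeness and obtained $q\ge11\Delta/6$. Their appendix, which builds on Carlson and Vigoda [CV], gives $q\ge1.809\Delta$ for $\Delta\ge125$. To our knowledge this is the best threshold for large $\Delta$. It is also the best threshold for deterministic approximate counting [CFGZZ].

For triangle-free graphs, [LSS] gives $q\ge\alpha\Delta+O_\alpha(1)$ for every $\alpha>1.7632\ldots$. For girth at least five and large $\Delta$, the appendix of [SS] gives $q\ge(1+\delta)\Delta$.

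More is known about randomised sampling. For large $\Delta$, the Glauber dynamics for colourings of general $n$-vertex graphs has spectral gap $\Omega(1/n)$ above about $1.7408\Delta$ by Li and Oveis Gharan [LO], and for $q\ge(1+1/e+\gamma)\Delta$ by Yang [Y]. These results bound influences in $\ell^2$. They do not supply the $\ell^1$ bound needed for the transfer theorem of [SS].

### New results

We consider two settings.

- **(G)** $\mathcal G$ is the class of all graphs of maximum degree at most $\Delta$, and $q\ge3\Delta/2$.
- **(T)** $\mathcal G$ is the class of triangle-free graphs of maximum degree at most $\Delta$, and $q\ge1.31\Delta$.

**Theorem 1.** *There is an absolute constant $\Delta_0$ such that the following holds for $\Delta\ge\Delta_0$, in both (G) and (T). There is $\varepsilon=\varepsilon(q,\Delta)>0$ such that $\widehat Z_G^\tau(z)\ne0$ for every $G\in\mathcal G$, every pinning $\tau$, and every $z\in\mathbb C$ with $\operatorname{dist}(z,[0,1])<\varepsilon$.*

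For $x\in[0,1]$, let $\mu^\tau_{G,x}$ be the law on $[q]^{V\setminus\Lambda}$ with weights $x^{m_G(\sigma)-m_G(\tau)}$. When $q\ge\Delta+1$, greedy colouring shows that it is well defined at $x=0$. Let $W_1$ denote the Wasserstein distance for the Hamming metric.

**Theorem 2 (coupling independence).** *There is an absolute constant $C$ such that, under the hypotheses of Theorem 1,*
$$W_1\big(\mu_{G,x}^{\tau\cup\{r\mapsto i\}},\ \mu_{G,x}^{\tau\cup\{r\mapsto j\}}\big)\le C\sqrt q \tag{1}$$
*for all $G\in\mathcal G$, pinnings $\tau$, unpinned vertices $r$, colours $i,j$, and $x\in[0,1]$.*

**Corollary 3.** *Under the hypotheses of Theorem 1:*

1. *For fixed $q,\Delta$ and rational $x\in[0,1]$, there is a deterministic FPTAS for $Z_G(x)$ on $\mathcal G$.*
2. *There is $\theta(q,\Delta)>0$ such that $\sum_{\sigma\text{ proper}}\prod_v\lambda_{v,\sigma_v}\ne0$ whenever $G\in\mathcal G$ and all $|\lambda_{v,c}-1|<\theta$.*
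3. *For every $x\in[0,1]$, the heat-bath Glauber dynamics on an $n$-vertex graph in $\mathcal G$ has spectral gap $\Omega(1/n)$, with an absolute constant.*

Since $1.31<1+1/e$, part 3 also improves the sampling threshold for triangle-free graphs. For proper colourings of general graphs, part 3 is already covered by [Y].

The constant $\Delta_0$ is large and we do not compute it. Together with [SS], Theorem 1 gives zero-freeness for all $\Delta\ge2$ when $q\ge\min\{11\Delta/6,\ 3\Delta/2+\Delta_0/3\}$.

We use the following transfer theorem.

**Theorem A** ([SS, Theorem 3.1 and Proposition 5.1]). *Let $\Delta\ge2$ and $q\ge\Delta+1$. Let $\mathcal G$ be a class of graphs of maximum degree at most $\Delta$ that is closed under induced subgraphs. If the left side of (1) is bounded uniformly in $G\in\mathcal G,\tau,r,i,j$ and $x\in[0,1]$, then the conclusions of Theorem 1 and Corollary 3(2) hold for $\mathcal G$.*

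### Method and credit

Write the Glauber generator as $H=\sum_vD_v$. The Bochner method [BCDP] bounds the spectral gap by expanding $\|Hf\|^2$. It was recently applied to colourings in [CL, Ha, LO, Y]. Lemma 5 below is a Potts version of the isolation of same-colour cross terms in [Ha, LO, Y]. Treating one colour class as a hard-core gas is the idea of [Y], and [LO] has a related construction. Comparing laws through the Poisson equation of the Glauber dynamics comes from Stein's method [BN, RR].

There are three new ingredients.

- We bound a single term $\langle D_vf,Hf\rangle$ at a well-chosen vertex, instead of the sum over $v$. This gives Wasserstein bounds.
- We split each $D_vf$ into its positive and negative parts. For nonnegative functions, edges inside a neighbourhood contribute terms of a favourable sign.
- We prove an inequality of Motzkin–Straus type. It says that if a vertex can persistently have few available colours, then every large part of its neighbourhood is dense.

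## 2. A maximum principle

After pinning, the model consists of a graph on the free vertices and counts $b_v(c)$ of pinned neighbours of colour $c$, with $\deg v+\sum_cb_v(c)\le\Delta$. From now on $V$, $N(v)$, $\deg v$ and $u\sim v$ refer to the free graph. Fix $x\in(0,1)$ and put $t=1-x$. The Gibbs law
$$\mu(\sigma)\propto\prod_vx^{b_v(\sigma_v)}\prod_{uv\in E}x^{\mathbf 1[\sigma_u=\sigma_v]}$$
has full support. Expectations, norms and inner products refer to $\mu$ unless stated otherwise.

Throughout, $\Delta$ is large and all implied constants are absolute. In particular they do not depend on $q$, $x$ or the graph. We write $o(1)$ for $O(\Delta^{-1/4})$.

Define the following functions of $\sigma$:
$$n_v(c)=b_v(c)+|\{u\sim v:\sigma_u=c\}|,\qquad \ell_v=\sum_cx^{n_v(c)},\qquad p_v(c)=\frac{x^{n_v(c)}}{\ell_v}.$$
We write $p_v(c\mid\sigma)$ when the configuration needs to be shown. Since $x^n\ge1-tn$, we have $\ell_v\ge q-t\Delta$. Hence $p_v(c)=O(1/\Delta)$, and $p_v(c)\le2/\Delta$ in (G).

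Let $\sigma^{I\leftarrow c}$ be $\sigma$ with the vertices of $I$ recoloured $c$. Recolouring one vertex changes any $\ell_u$ by at most $1$. Therefore
$$x^{|I\cap N(u)|}\,p_u(c\mid\sigma)\le(1+O(1/\Delta))\,p_u(c\mid\sigma^{I\leftarrow c})\qquad(|I|\le3). \tag{2}$$

Let $E_vf(\sigma)=\sum_cp_v(c)f(\sigma^{v\leftarrow c})$, $D_v=\mathrm{Id}-E_v$ and $H=\sum_vD_v$. Both $E_v$ and $D_v$ are orthogonal projections, and projections at nonadjacent vertices commute. We often use the identity
$$\mathbb E\big[p_v(c)\,g(\sigma^{v\leftarrow c})\big]=\mathbb E\big[\mathbf 1[\sigma_v=c]\,g\big]. \tag{3}$$

**Theorem 4 (maximum principle).** *There is an absolute constant $c_0>0$ such that, for large $\Delta$ in (G) and (T), every $f:[q]^V\to\mathbb R$ satisfies*
$$\max_v\,\langle D_vf,Hf\rangle\ \ge\ c_0\max_v\|D_vf\|^2 .$$

**Proof of Theorems 1 and 2 and Corollary 3, assuming Theorem 4.** Both laws in (1) are continuous in $x\in[0,1]$, so we may assume $0<x<1$. Take the model pinned by $\tau$ and reset $b_r$ to zero. The two laws in (1) are then $\mu$ conditioned on $\sigma_r=i$ and on $\sigma_r=j$.

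Let $F$ be a $1$-Lipschitz function of the spins other than $\sigma_r$. The kernel of $H$ consists of the constants, so we can solve $Hf=F-\mathbb EF$. Since $|D_vF|\le1$,
$$\langle D_vf,Hf\rangle=\langle D_vf,D_vF\rangle\le\|D_vf\|.$$
Theorem 4 gives $\max_v\|D_vf\|\le1/c_0$.

Let $g=\mathbf 1[\sigma_r=i]$. Then $Hg=D_rg$, so
$$|\operatorname{Cov}(F,g)|=|\langle Hf,g\rangle|=|\langle D_rf,g\rangle|\le c_0^{-1}\sqrt{\mathbb Eg}.$$
With probability at least $(1-O(1/\Delta))^\Delta=\Omega(1)$, no neighbour of $r$ has colour $i$. On that event $p_r(i)\ge1/q$. Thus $\mathbb Eg=\Omega(1/q)$ and $|\mathbb E[F\mid\sigma_r=i]-\mathbb EF|=O(\sqrt q)$. The same holds for $j$, and Kantorovich duality proves Theorem 2.

Theorem A now gives Theorem 1 and Corollary 3(2). Part 1 follows from Theorem 1 by interpolation from $z=1$ [Ba, PR], as in [LSS, SS].

For part 3, apply Theorem 4 to a nonconstant eigenfunction of $H$. Its eigenvalue is at least $c_0$, so $c_0\operatorname{Var}f\le\sum_v\|D_vf\|^2$ for all $f$. This inequality extends to $x\in\{0,1\}$ by continuity. ∎

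The rest of the paper proves Theorem 4.

## 3. Reduction to one neighbourhood

For an edge $uv$, define the bilinear form
$$T_{uv}(Y,Y')=t\,\mathbb E\sum_cp_u(c)p_v(c)\,Y(\sigma^{u\leftarrow c})\,Y'(\sigma^{v\leftarrow c}).$$
It is nonnegative on nonnegative functions, and $T_{uv}(Y,Y')=T_{vu}(Y',Y)$. Given $f$, put $X_v=D_vf$.

**Lemma 5.** *If $u\ne v$ are nonadjacent, then $\langle X_u,X_v\rangle=\|D_uX_v\|^2$. If $u\sim v$, then*
$$\langle X_u,X_v\rangle=\|D_uX_v\|^2+T_{uv}(X_u,X_v)+O(\Delta^{-2})\big(\|X_u\|^2+\|X_v\|^2\big).$$

**Proof.** The first claim holds because $D_u$ and $D_v$ commute.

For the second, it suffices to work conditionally on all spins except $(\sigma_u,\sigma_v)=(i,j)$. Their law is
$$\pi(i,j)=\alpha(i)\alpha'(j)\omega(i,j)/\zeta,\qquad \omega(i,j)=1-t\mathbf 1[i=j].$$
Here $\alpha,\alpha'$ are probability vectors with entries $O(1/\Delta)$, and $\zeta=1-O(1/\Delta)$. The marginals of $\pi$ equal $\alpha,\alpha'$ up to factors $1+O(1/\Delta)$.

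Let $Q(i)$ and $P(j)$ have $\pi$-mean zero. Then $\sum\alpha Q=t\sum\alpha\alpha'Q=O(1/\Delta)\|Q\|$, and likewise for $P$. Also $\zeta\langle Q,P\rangle=(\sum\alpha Q)(\sum\alpha'P)-t\sum\alpha\alpha'QP$. Therefore
$$\langle Q,P\rangle=-t\sum_c\alpha(c)\alpha'(c)Q(c)P(c)+O(\Delta^{-2})\|Q\|\|P\|. \tag{4}$$
The right side is $O(1/\Delta)\|Q\|\|P\|$. It follows that
$$\|E_uQ\|=O(1/\Delta)\|Q\|,\qquad\|E_vP\|=O(1/\Delta)\|P\|. \tag{5}$$

Now take $Q=E_vf-\mathbb Ef$ and $P=E_uf-\mathbb Ef$, and put
$$\psi_u=E_vX_u=Q-E_vP,\qquad\psi_v=E_uX_v=P-E_uQ.$$
By (5), $\|P\|=O(\|X_u\|+\|X_v\|)$. Applying $D_u$ to $X_u=X_v+Q-P$ gives $X_u=D_uX_v+D_uQ$. Since $\langle Q,X_v\rangle=0$,
$$\langle X_u,X_v\rangle-\|D_uX_v\|^2=-\langle Q,\psi_v\rangle=-\langle\psi_u,\psi_v\rangle-\langle E_vP,E_v\psi_v\rangle .$$
By (4) and (5), this equals $T':=t\sum_c\alpha(c)\alpha'(c)\psi_u(c)\psi_v(c)$ up to the permitted error.

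Both $T'$ and $T_{uv}(X_u,X_v)$ are linear combinations of the products $X_u(c,j)X_v(i,c)$. Up to factors $1+O(1/\Delta)$, their coefficients are $t\pi(c,j)\pi(i,c)$ and $t\pi(c,j)\pi(i,c)\omega(i,j)$, respectively. So they differ by at most
$$O(1)\sum_{i,j,c}\pi(c,j)\pi(i,c)\big(\Delta^{-1}+\mathbf 1[i=j]\big)\big(X_u(c,j)^2+X_v(i,c)^2\big).$$
The marginals of $\pi$ are $O(1/\Delta)$ and its entries are $O(\Delta^{-2})$, so this is also within the permitted error. ∎

Fix
$$\beta=0.44\ \text{ in (G)},\qquad\beta=0.4\ \text{ in (T)}.$$
For a family $Y=(Y_v)_{v\in V}$ of **nonnegative** functions, define
$$J_v(Y)=\beta\|Y_v\|^2+\sum_{u\ne v}\|D_uY_v\|^2+\sum_{u\sim v}T_{uv}(Y_u,Y_v),$$
$$B_{v,c}=t\sum_{u\sim v}p_u(c)\,Y_u(\sigma^{u\leftarrow c}),\qquad R_v(Y)=\mathbb E\sum_cp_v(c)\,B_{v,c}^2 .$$
Every term of $J_v(Y)$ is nonnegative, and $R_v(Y)=0$ if $v$ is isolated.

**Proposition 6.** *For large $\Delta$ in (G) and (T), every nonnegative family $Y$ and every non-isolated vertex $v$ satisfy*
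$$\frac{R_v(Y)}{4(1-\beta)}\le\frac{0.998}{\deg v}\sum_{u\sim v}J_u(Y).$$

**Proof of Theorem 4, assuming Proposition 6.** Put $M=\max_v\|X_v\|$. Lemma 5 gives
$$\langle X_v,Hf\rangle\ge\|X_v\|^2+\sum_{u\ne v}\|D_uX_v\|^2+\sum_{u\sim v}T_{uv}(X_u,X_v)-O(M^2/\Delta).$$
Split $X_v=X_v^+-X_v^-$ into its positive and negative parts. Since $\langle D_uX_v^+,D_uX_v^-\rangle=-\langle E_uX_v^+,E_uX_v^-\rangle\le0$, we have
$$\|D_uX_v\|^2\ge\|D_uX_v^+\|^2+\|D_uX_v^-\|^2.$$
By Cauchy–Schwarz and (3), the terms of mixed sign satisfy
$$\sum_{u\sim v}T_{uv}(X_u^\pm,X_v^\mp)\le\|X_v^\mp\|\,R_v(X^\pm)^{1/2}\le(1-\beta)\|X_v^\mp\|^2+\frac{R_v(X^\pm)}{4(1-\beta)}.$$
Consequently
$$\langle X_v,Hf\rangle\ge J_v(X^+)+J_v(X^-)-\frac{R_v(X^+)+R_v(X^-)}{4(1-\beta)}-O(M^2/\Delta).$$
Choose $v$ to maximise $J_v(X^+)+J_v(X^-)$. This maximum is at least $\beta M^2$. Proposition 6 then gives $\langle X_v,Hf\rangle\ge(0.002\beta-O(1/\Delta))M^2$. ∎

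## 4. Reduction to a pointwise inequality

Fix $v$ and a nonnegative family $Y$. Write $N=N(v)$, $d=|N|\ge1$, $J_u=J_u(Y)$ and $\bar J=d^{-1}\sum_{u\in N}J_u$. From now on, sums over $u$ and $w$ range over $N$.

### 4.1 Inserting a colour into the neighbourhood

Let $k(u,w)$ equal $1$ if $u=w$, $t$ if $u\sim w$, and $0$ otherwise. Fix a colour $c$ and a configuration $\sigma$, and put $\lambda_u=tp_u(c\mid\sigma)$. Then $\sum_u\lambda_u=O(1)$.

For a sequence $I=(u_1,\dots,u_j)\in N^j$, write $\sigma^I=\sigma^{I\leftarrow c}$, and let $Iu$ be $I$ with $u$ appended. Define
$$\lambda_u^I=\lambda_u\prod_{i\le j}(1-k(u,u_i)),\qquad W(I)=\prod_{i\le j}\lambda_{u_i}^{(u_1,\dots,u_{i-1})},\qquad\xi_u^I=Y_u(\sigma^{Iu}).$$
The weight $W(I)$ vanishes if $I$ has a repeated entry. Writing $\xi_u=\xi_u^\emptyset$, we have $B_{v,c}=\sum_u\lambda_u\xi_u$. Finally, put
$$\Gamma^I=\beta\sum_u\lambda^I_u(\xi_u^I)^2+\sum_{u,w}\lambda_u^I\lambda_w^I\Big[k(u,w)\,\xi_u^I\xi_w^I+(1-k(u,w))\,(\xi_u^{Iw}-\xi_u^I)^2\Big],$$
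$$\Phi_c=\sum_{j=0}^{K}\frac1{j!}\sum_{I\in N^j}W(I)\,\Gamma^I,$$
where $K=3$ in (G) and $K=d$ in (T). All terms are nonnegative.

**Lemma 7.** $\displaystyle\ \mathbb E\sum_cx^{n_v(c)}\Phi_c\le(1+O(1/\Delta))\,td\,\bar J.$

**Proof.** Write $\lesssim$ for an inequality that holds up to a factor $1+O(1/\Delta)$. Write $\Gamma_c(\sigma)$ for $\Gamma^\emptyset$.

Let $I$ have $j\le K$ distinct entries. By (2), $\lambda_u^I\lesssim tp_u(c\mid\sigma^I)$. Hence
$$\Gamma^I\lesssim\Gamma_c(\sigma^I),\qquad W(I)\lesssim t^j\prod_{i\le j}p_{u_i}\big(c\mid\sigma^{(u_1,\dots,u_{i-1})}\big).$$
In (T) the set $N$ is independent, so these bounds hold for every $j$ with no error factor.

We also have $n_v(c\mid\sigma)\ge n_v(c\mid\sigma^I)-j$. Applying (3) successively at $u_1,\dots,u_j$ gives
$$\mathbb E\big[x^{n_v(c)}W(I)\Gamma^I\big]\lesssim\mathbb E\big[\mathbf 1[\sigma\equiv c\text{ on }I]\;t^jx^{n_v(c)-j}\,\Gamma_c\big].$$
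Sum over $I$ with weights $1/j!$. Since $\sum_j\binom njt^jx^{n-j}=1$, we obtain $\mathbb E[x^{n_v(c)}\Phi_c]\lesssim\mathbb E\Gamma_c$.

It remains to bound $\mathbb E\sum_c\Gamma_c$, which we do term by term.

- By (3), the first sum contributes $t\beta\sum_u\|Y_u\|^2$.
- The $k$-term with $u=w$ contributes $O(1/\Delta)\,t\|Y_u\|^2$.
- The $k$-term with $u\sim w$ contributes $t^2T_{uw}(Y_u,Y_w)$.
- By (2) and (3), the $(1-k)$-term with $u\ne w$ contributes
$$\lesssim t^2\,\mathbb E\Big[p_w(\sigma_u)\big(Y_u(\sigma^{w\leftarrow\sigma_u})-Y_u(\sigma)\big)^2\Big]\le t^2\|D_wY_u\|^2 .$$

For the last inequality, condition on all spins except $\sigma_w$. For any law $p$, function $g$ and colour $c$,
$$p(c)\sum_ip(i)(g(c)-g(i))^2\le\sum_{i<j}p(i)p(j)(g(i)-g(j))^2=\operatorname{Var}_p g.$$

Since $t^2\le t$, the total is $\lesssim t\sum_uJ_u$. ∎

### 4.2 The effective number of available colours

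Put $\mathcal E(\varphi)=\sum_{u\in N}\|D_u\varphi\|^2$. Let $A$ be the least number for which some function $\varphi$ supported on $\{\ell_v\le A\}$ satisfies
$$\|\varphi\|=1,\qquad\mathcal E(\varphi)\le\sqrt\Delta .$$
The minimum exists because $\ell_v$ takes finitely many values and $\mathcal E(1)=0$. Clearly $A\ge q-t\Delta$. Fix such a $\varphi$, and let $\nu=\varphi^2\mu$. This is a probability measure under which $\ell_v\le A$.

**Lemma 8.**

(a) *Every function $g$ satisfies $\mathbb E\big[g^2\mathbf 1[\ell_v\le A-\sqrt\Delta]\big]\le2\Delta^{-1/2}\big(\|g\|^2+\mathcal E(g)\big)$.*

(b) *If $|g_u|\le1$ for all $u\in N$, then $\sum_u|\mathbb E_\nu g_u-\mathbb E_\nu E_ug_u|\le3\Delta^{3/4}$.*

**Proof.** Let $\sigma'$ be obtained from $\sigma\sim\mu$ by a heat-bath update at $u$. Then $\|D_ug\|^2=\frac12\mathbb E(g(\sigma)-g(\sigma'))^2$.

(a) Let $\chi=\min\{1,(A-\ell_v)_+/\sqrt\Delta\}$. Recolouring one vertex changes $\chi$ by at most $\Delta^{-1/2}$, so $\mathcal E(g\chi)\le2\mathcal E(g)+\|g\|^2$. The function $g\chi$ is supported on $\{\ell_v<A\}$. By the minimality of $A$, we get $\sqrt\Delta\,\|g\chi\|^2\le\mathcal E(g\chi)$.

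(b) The term indexed by $u$ is
$$|\langle D_u(\varphi^2),g_u\rangle|\le\mathbb E|\varphi(\sigma)^2-\varphi(\sigma')^2|\le2\sqrt2\,\|D_u\varphi\|.$$
Moreover $\sum_u\|D_u\varphi\|\le\sqrt{d\,\mathcal E(\varphi)}\le\Delta^{3/4}$. ∎

**Lemma 9.** *If $B_{v,c}^2\le\kappa\,\Phi_c$ for all $c$ and $\sigma$, then*
$$R_v(Y)\le\Big((1+o(1))\frac{\kappa\,td}{A}+o(1)\Big)\bar J.$$

**Proof.** Recall that $R_v(Y)=\mathbb E\big[\ell_v^{-1}\sum_cx^{n_v(c)}B_{v,c}^2\big]$. By Lemma 7, the event $\ell_v>A-2\sqrt\Delta$ contributes at most $(1+o(1))\kappa\,td\,\bar J/A$.

On the complementary event, use $\ell_v^{-1}=O(1/\Delta)$ and $B_{v,c}^2\le O(1)\sum_u\lambda_u\xi_u^2$. On that event we also have $\ell_v(\sigma^{u\leftarrow c})\le A-\sqrt\Delta$. By (3) and Lemma 8(a), its contribution is at most
$$O(1/\Delta)\sum_u\mathbb E\big[Y_u^2\,\mathbf 1[\ell_v\le A-\sqrt\Delta]\big]=O(\Delta^{-3/2})\sum_uJ_u .$$
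Here we used $\|Y_u\|^2+\mathcal E(Y_u)=O(J_u)$. ∎

## 5. Proof of Proposition 6 for general graphs

In (G) we have $\beta=0.44$, $\lambda_u\le2t/\Delta$ and $\sum_u\lambda_u\le2$. Put $a=A/\Delta$, so $a\ge1/2$. For fixed $c$ and $\sigma$, define
$$B^I=\sum_u\lambda_u^I\xi_u^I,\qquad S^I=\sum_u\lambda_u^I(\xi_u^I)^2,\qquad U^I=\sum_{u,w}\lambda_u^I\lambda_w^I\,k(u,w)\,\xi_u^I\xi_w^I.$$
We omit the superscript when $I$ is empty, so $B=B_{v,c}$.

**Lemma 10.** $\ \Phi_c\ge0.58\,B^2+0.42\,(U+S/2)$.

**Proof.** Put $\Phi^I=\Gamma^I$ for $|I|=3$. For $|I|<3$, put
$$\Phi^I=\Gamma^I+\frac1n\sum_w\lambda_w^I\Phi^{Iw},\qquad n=|I|+1 .$$
Then $\Phi^\emptyset=\Phi_c$.

*Claim.* Suppose that $P,Q\ge0$ and $\Phi^{Iw}\ge PS^{Iw}+Q(B^{Iw})^2$ for every $w$. Let $s\ge0$ and
$$0\le\gamma\le\frac P{n+P},\qquad0\le\delta\le\frac{nQ}{(n+P)(n+P+2Q)}.$$
Then, with $P'=\beta-\delta s^2$ and $Q'=\gamma+2\delta s$,
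$$\Phi^I\ge P'S^I+Q'(B^I)^2+(1-Q')U^I. \tag{6}$$

To prove the claim, use the inner product $\langle\cdot,\cdot\rangle_w$ on $\mathbb R^N$ with weights $\lambda_u^{Iw}$. Its total mass $y$ is at most $2$. By hypothesis,
$$\Phi^I\ge\beta S^I+U^I+\sum_w\lambda_w^I\Big[\|\xi^{Iw}-\xi^I\|_w^2+\frac{P\|\xi^{Iw}\|_w^2+Q\langle\xi^{Iw},1\rangle_w^2}n\Big].$$
Minimise the bracket over all real vectors $\xi^{Iw}$, using the scalar identity
$$\min_\eta\big\{(\eta-\xi)^2+L\eta^2/n\big\}=\frac{L}{n+L}\,\xi^2.$$
Here $L=P+Qy$ on the constant vectors and $L=P$ on their orthogonal complement. The minimum is
$$\frac P{n+P}\|\xi^I\|_w^2+\frac{nQ}{(n+P)(n+P+Qy)}\langle\xi^I,1\rangle_w^2\ \ge\ \gamma\|\xi^I\|_w^2+\delta\langle\xi^I,1\rangle_w^2 .$$
By the symmetry of $k$ and the AM–GM inequality,
$$\sum_w\lambda_w^I\|\xi^I\|_w^2\ge\sum_{u,w}\lambda_u^I\lambda_w^I(1-k(u,w))\,\xi_u^I\xi_w^I=(B^I)^2-U^I.$$
Also $\langle\xi^I,1\rangle_w^2\ge2s\,\xi_w^I\langle\xi^I,1\rangle_w-s^2(\xi_w^I)^2$, so
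$$\sum_w\lambda_w^I\langle\xi^I,1\rangle_w^2\ge2s\big((B^I)^2-U^I\big)-s^2S^I.$$
These bounds together prove (6).

For $|I|=3$ we have $\Phi^I\ge0.44\,S^I$. Apply the claim three times with the parameters below. After each of the first two steps, discard the nonnegative term $(1-Q')U^I$.

| $n$ | $(P,Q)$ | $\gamma$ | $\delta$ | $s$ | $(P',Q')$ |
|---|---|---|---|---|---|
| 3 | $(0.44,\ 0)$ | 0.125 | 0 | 0 | $(0.44,\ 0.125)$ |
| 2 | $(0.44,\ 0.125)$ | 0.18 | 0.038 | 1 | $(0.402,\ 0.256)$ |
| 1 | $(0.402,\ 0.256)$ | 0.2855 | 0.095 | 1.55 | $(0.2117625,\ 0.58)$ |

The last row gives $\Phi_c\ge0.21\,S+0.58\,B^2+0.42\,U$. ∎

The next lemma is the density statement: when $a$ is small, every large part of $N$ contains many edges.

**Lemma 11.** *For every $m\in[0,1]^N$,*
$$\frac t\Delta\sum_um_u\le\frac{t^2}{\Delta^2}\sum_{u,w}k(u,w)\,m_um_w+\frac{7a-3}2+o(1). \tag{7}$$

**Proof.** Write $\bar m$ for the left side of (7) and $U(m)$ for the first term on the right. Define
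$$\rho_u=x^{n_v(\sigma_u)-1}\in(0,1],\qquad z=\frac t\Delta\sum_u\mathbb E_\nu(1-\rho_u),$$
$$r_c=t\sum_um_up_u(c),\qquad F_i=\frac1\Delta\,\mathbb E_\nu\sum_cx^{n_v(c)}\,r_c^{\,i}\quad(i=0,1,2).$$
As $x\to0$, the function $1-\rho_u$ tends to the indicator that the colour of $u$ is repeated around $v$. Since $2r_c\le1+r_c^2$ and $F_0\le a$,
$$2F_1\le a+F_2. \tag{8}$$

*Step 1: repeated colours increase $\ell_v$.* For $n\ge1$, pairing $j$ with $n-1-j$ gives
$$x^n=1-tn+t\sum_{j=0}^{n-1}(1-x^j)\ge1-tn+\frac{tn}2\,(1-x^{n-1}).$$
Summing over colours gives $\ell_v\ge q-t\Delta+\frac t2\sum_u(1-\rho_u)$. Take the $\nu$-expectation and use $q-t\Delta\ge\Delta/2$ to obtain
$$z\le2a-1. \tag{9}$$

*Step 2: the first moment.* We have $E_u\rho_u=\sum_cp_u(c)x^{n_v(c)}+O(1/\Delta)$, since only the term $c=\sigma_u$ differs. By Lemma 8(b),
$$F_1=\frac t\Delta\sum_um_u\,\mathbb E_\nu\rho_u+o(1)\ge\bar m-z-o(1). \tag{10}$$

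*Step 3: the second moment.* Expand
$$F_2=\frac{t^2}\Delta\sum_{u,w}m_um_w\,\mathbb E_\nu\sum_cx^{n_v(c)}p_u(c)p_w(c),$$
and split each term using $1=k(u,w)+(1-k(u,w))$. Since $\sum_cp_u(c)p_w(c)\le2/\Delta$, the $k$-part is at most $2U(m)$.

For $u\ne w$, let $n^{uw}(c)$ be $n_v(c)$ with $u$ and $w$ not counted. Put
$$g_u=\sum_{w\ne u}m_w\,p_w(\sigma_u)\,x^{n^{uw}(\sigma_u)},\qquad h_w=t\sum_{u\ne w}m_u\,\mathbf 1[\sigma_u=\sigma_w]\,x^{n^{uw}(\sigma_w)}.$$
Then $0\le g_u\le2$. With $n=n_v(\sigma_w)$, we also have
$$0\le h_w\le t(n-1)x^{n-2}\le1-x^{n-1}=1-\rho_w .$$
By (2) and $x^{n_v(c)}\le x^{n^{uw}(c)}$, the $(1-k)$-part of $F_2$ is at most
$$\frac{t^2}\Delta\sum_um_u\,\mathbb E_\nu E_ug_u+O(1/\Delta).$$
The definitions give the identity $t\sum_um_ug_u=\sum_wm_wE_wh_w$. Apply Lemma 8(b) first to the functions $g_u/2$ and then to the functions $h_w$. The last display becomes $\frac t\Delta\sum_wm_w\mathbb E_\nu h_w+o(1)$, which is at most $z+o(1)$. Thus
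$$F_2\le2U(m)+z+o(1). \tag{11}$$

Combining (8)–(11) gives
$$2\bar m\le2U(m)+a+3z+o(1)\le2U(m)+7a-3+o(1).\qquad∎$$

**Proof of Proposition 6 in (G).** Inequality (7) holds uniformly for every vector $m$, so we may choose $m$ separately for each $c$ and $\sigma$. For $s>0$, take
$$m_u=\min\{1,\ s\Delta\lambda_u\xi_u/t\}.$$
Using $y-y^2/4\le\min\{1,y\}\le y$ and $\lambda_u\le2t/\Delta$, we get
$$sB\le s^2\,(U+S/2)+\frac{7a-3}2+o(1).$$
The error term does not depend on $s$. Put $p=14a-6$, so that $p\ge1$. Optimising over $s$ gives
$$B^2\le(1+o(1))\,p\,(U+S/2).$$
By Lemma 10, the hypothesis of Lemma 9 holds with $\kappa=(1+o(1))/(0.58+0.42/p)$. By AM–GM,
$$a\Big(0.58+\frac{0.42}p\Big)=\frac{3.9+0.58\,p+2.52/p}{14}\ge\frac{3.9+2\sqrt{1.4616}}{14}>\frac{6.3}{14}=0.45 .$$
Since $td/A\le1/a$, Lemma 9 gives $R_v(Y)\le(20/9+o(1))\bar J$. Finally,
$$20/9<2.223<0.998\cdot2.24=0.998\cdot4(1-\beta).\qquad∎$$

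## 6. Proof of Proposition 6 for triangle-free graphs

In (T) we have $\beta=0.4$, and $N$ is an independent set.

**Lemma 12.** $\ B_{v,c}^2\le(1.46+o(1))\,\Phi_c$.

**Proof.** Put $y=\sum_u\lambda_u$, and write $\lambda_I=\prod_{w\in I}\lambda_w$ for a set $I$. Dropping the $k$-terms gives $\Phi_c\ge\sum_u\lambda_uC_u$, where
$$C_u=\sum_{I\subseteq N\setminus\{u\}}\lambda_I\Big[\beta(\xi_u^I)^2+\sum_{w\notin I\cup\{u\}}\lambda_w(\xi_u^{Iw}-\xi_u^I)^2\Big].$$

On $\{0,1\}$ with weights $(1,\lambda)$, the form $\lambda(g(1)-g(0))^2$ has eigenvalues $0$ and $1+\lambda$. The squares of its normalised eigenfunctions at $0$ are $1/(1+\lambda)$ and $\lambda/(1+\lambda)$, respectively. Expand $I\mapsto\xi_u^I$ in the product eigenbasis and apply Cauchy–Schwarz. This gives
$$\xi_u^2\le C_u\;\mathbf E\frac1{\beta+L_u},$$
where $L_u$ is a sum of independent Bernoulli variables with means $\lambda_w/(1+\lambda_w)$, $w\ne u$.

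By Le Cam's inequality, $L_u$ is within $O(1/\Delta)$ in total variation of a Poisson variable $L$ of mean $y=O(1)$. Hence
$$B_{v,c}^2\le y\sum_u\lambda_u\xi_u^2\le\Big(y\,\mathbf E\frac1{0.4+L}+o(1)\Big)\Phi_c .$$

It remains to bound the constant. We have
$$e^y\Big(y\,\mathbf E\frac1{0.4+L}-1.46\Big)=\sum_{j\ge0}\Big(\frac j{j-0.6}-1.46\Big)\frac{y^j}{j!}\le h(y)-1.46,$$
where
$$h(y)=1.04y-0.015y^2-0.035y^3-0.0118y^4-0.0026y^5-0.0004y^6.$$
The function $h$ is concave on $[0,\infty)$. It satisfies $h(1.9)<1.445$, $0<h'(1.9)<0.06$ and $h'(2)<0$. So its maximum lies in $[1.9,2]$ and is less than $1.451$. ∎

The last lemma is the usual local-uniformity estimate for triangle-free graphs (see [HV]), transferred to $\nu$.

**Lemma 13.** $\ td/A\le1.638+o(1)$.

**Proof.** Write $N=\{u_1,\dots,u_d\}$. The projections $E_{u_i}$ commute; let $\Pi$ be their product. Then
$$\ell_v-\Pi\ell_v=\sum_iD_{u_i}g_i,\qquad g_i=E_{u_1}\cdots E_{u_{i-1}}D_{u_i}\ell_v,\qquad|g_i|\le1 .$$
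By Lemma 8(b), $\mathbb E_\nu\Pi\ell_v\le A+3\Delta^{3/4}=(1+o(1))A$.

Put $Q=\sum_cx^{b_v(c)}$, so $Q\ge q-t(\Delta-d)$. Put $y_c=t\sum_up_u(c)$, so $\sum_cy_c=td$. By Jensen's inequality,
$$\Pi\ell_v=\sum_cx^{b_v(c)}\prod_u(1-tp_u(c))\ge(1-o(1))\sum_cx^{b_v(c)}e^{-y_c}\ge(1-o(1))\,Qe^{-td/Q}.$$
Thus $td/A\le(1+o(1))\,se^s$, where
$$s=\frac{td}Q\le\frac{td}{q-t\Delta+td}\le\frac{t\Delta}q\le\frac1{1.31}.$$
Finally, $e^{1/1.31}/1.31<1.638$. ∎

Lemmas 9, 12 and 13 give $R_v(Y)\le(1.46\cdot1.638+o(1))\bar J$. Since
$$1.46\cdot1.638<2.392<0.998\cdot2.4=0.998\cdot4(1-\beta),$$
Proposition 6 holds in (T). This completes the proof of Theorem 4, and hence of Theorems 1 and 2 and Corollary 3. ∎

## References

- [Ba] A. Barvinok, *Combinatorics and Complexity of Partition Functions*, Springer, 2016.
- [BBR] F. Bencs, K. Berrekkal, G. Regts, *Deterministic approximate counting of colorings with fewer than 2Δ colors via absence of zeros*, 2026.
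- [BCDP] A.-S. Boudou, P. Caputo, P. Dai Pra, G. Posta, *Spectral gap estimates for interacting particle systems via a Bochner-type identity*, J. Funct. Anal., 2006.
- [BN] G. Bresler, D. Nagaraj, *Stein's method for stationary distributions of Markov chains and application to Ising models*, Ann. Appl. Probab., 2019.
- [CFGZZ] X. Chen, W. Feng, H. Guo, X. Zhang, Z. Zou, *Deterministic counting from coupling independence*, FOCS 2025.
- [CL] X. Chen, K. Liu, *A spectral local-to-global principle for spin systems on graphs with girth at least five*, arXiv:2608.25491.
- [CV] C. Carlson, E. Vigoda, *Flip dynamics for sampling colorings: improving (11/6−ε) using a simple metric*, SODA 2025.
- [Ha] A. Haqi, *Sampling line-graph colorings with constant extra colors*, arXiv:2609.27440.
- [HV] T. Hayes, E. Vigoda, *Coupling with the stationary distribution and improved sampling for colorings and independent sets*, Ann. Appl. Probab., 2006.
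- [LO] A. Li, S. Oveis Gharan, *Local-to-global theorems based on cones with applications to graph coloring*, arXiv:2610.37721.
- [LSS] J. Liu, A. Sinclair, P. Srivastava, *Correlation decay and partition function zeros: algorithms and phase transitions*, SIAM J. Comput.; preliminary version in FOCS 2019.
- [PR] V. Patel, G. Regts, *Deterministic polynomial-time approximation algorithms for partition functions and graph polynomials*, SIAM J. Comput., 2017.
- [RR] G. Reinert, N. Ross, *Approximating stationary distributions of fast mixing Glauber dynamics, with applications to exponential random graphs*, Ann. Appl. Probab., 2019.
- [SS] S. Shao, K. Shi, *Coupling independence implies zero-freeness*, arXiv:2610.12456.
- [Y] X. Yang, *Glauber dynamics for sampling colorings: rapid mixing above (1+1/e)Δ via hidden hard-core models*, arXiv:2611.04699.
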